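\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbb #1}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{On classification of bi-Hamiltonian systems of PDE\\ in several fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study polynomial homogeneous evolution systems, of any order and in any number of fields,
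whose linear part has distinct non-zero eigenvalues and which have a recursion operator,
as bi-Hamiltonian systems do.
We prove that a non-triangular system of this kind in at least two fields
is equivalent to a generalized Drinfeld-Sokolov system.
For two fields this leaves seven hierarchies.
\end{abstract}

\section{Introduction}\label{sec:1}

This paper is about the classification of integrable evolution systems
\begin{equation}\label{eq:sys}
\frac{du_i}{dt}=P_i(u,u',u'',\dots)\,,\qquad i=1,\dots,\ell\,.
\end{equation}
We call such a system \emph{regular of order} $n\geq2$ if
\begin{enumerate}[(i)]
\item
there are weights $\Delta_i>0$ such that $P_i$ is a homogeneous polynomial of weight $\Delta_i+n$,
where $u_j^{(m)}$ has weight $\Delta_j+m$;
\item
the matrix $S$ of its linear part $\sum_jS_{ij}u_j^{(n+\Delta_i-\Delta_j)}$
has distinct non-zero eigenvalues $\lambda_1,\dots,\lambda_\ell$.
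\end{enumerate}
For $\ell=1$ the integrable equations of this form were classified in all orders
by Sanders and Wang \cite{SW98}.
For $\ell\geq2$ the problem has remained open, see \cite{MNW09} and the introduction of \cite{DSKT13}.
For two fields there are lists in order $2$ \cite{MSY87,SW04}
and, for particular weights, in orders $3$ and $5$ \cite{Fou03,MNW09}.
The results known to us that cover all orders concern triangular systems \cite{BSW98,BSW01},
or symmetries modulo cubic terms \cite{Kam09}.
The main source of non-triangular examples is the construction of
Drinfeld and Sokolov \cite{DS85,Wil81,dGHM92}.

We solve the problem for all $\ell$ and $n$, taking as the definition of integrability
the existence of a homogeneous rational recursion operator.
This covers systems which are Hamiltonian for two non-degenerate homogeneous Poisson structures
of different weights, local or not.
The answer is a converse to the Drinfeld-Sokolov construction:
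\emph{a regular non-triangular system in $\ell\geq2$ fields which has a recursion operator
is equivalent, by a transformation of Miura type, to a generalized Drinfeld-Sokolov system}
(see Theorem \ref{thm:main}, and Proposition \ref{prop:converse} for the opposite direction).
For $\ell=2$ there are seven hierarchies, and the ratio $\lambda_2/\lambda_1$
is given by an explicit formula in every order (see Corollary \ref{cor:two}).

The starting point is an idea of De Sole, Kac and Turhan \cite{DSKT14}.
They replace a matrix differential operator by its kernel,
use the degree of the Dieudonn\'e determinant to recognize when the whole kernel has been found,
and read off the fate of the Lenard-Magri scheme from a Lie algebra structure on it.
We apply this idea with a spectral parameter.

First, for a recursion operator $R=B^{-1}A$ we study the kernel of $A-zB$.
A count of degrees shows that near $z=\infty$ it consists of Lenard-Magri sequences
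and of exponential solutions, and nothing else (see Proposition \ref{prop:kernel}).

Second, we attach to this kernel a finite dimensional Lie algebra.
In \cite{DSKT14} the Lie algebra is that of Casimirs.
Since we have no Poisson structure in general, we use the Lie algebra generated by
the characteristic elements of Marvan \cite{Mar93}, see also \cite{Sak95}.
Either the system has a linear quotient (Section \ref{sec:4}),
or this Lie algebra has a simple quotient whose roots are the exponents of exponential solutions.
In the latter case a Birkhoff factorization produces the Drinfeld-Sokolov variables (Section \ref{sec:5}).

The base field is $\mb C$ everywhere.

\section{Recursion operators and their kernels}\label{sec:2}

\subsection{Recursion operators, coverings and quotients}\label{sec:2.1}

Fix a regular system \eqref{eq:sys}.
Let $\mc V=\mb C[u_i^{(m)}]$, and let $\mc K$ be the algebraic closure of its field of fractions.
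Three derivations act on $\mc K$: the total derivative $\partial$,
the derivative $\partial_t$ along \eqref{eq:sys},
and the weight operator $E$, given by $Eu_i^{(m)}=(\Delta_i+m)u_i^{(m)}$. They satisfy
\begin{equation}\label{eq:comm}
[\partial,\partial_t]=0\,,\qquad [E,\partial]=\partial\,,\qquad [E,\partial_t]=n\partial_t\,.
\end{equation}
We write $f'=\partial f$ and $f_t=\partial_tf$.
If $f\in\mc K\setminus\mb C$, then $f,f',f'',\dots$ have increasing differential orders,
so they are algebraically independent.
If $f\in\mc K$ and $f'\in\mc V$, then $f\in\mc V$:
the variational derivative of $f'$ vanishes, so $f'-g'\in\mb C$ for some $g\in\mc V$, and then $f-g\in\mb C$.

Let $\mc P=\mc K((\partial^{-1}))$ be the skew field of pseudodifferential operators,
and $\mc K(\partial)\subset\mc P$ the skew field of fractions of $\mc K[\partial]$.
We give $\partial$ weight $1$.
A matrix $X$ over $\mc P$ has \emph{weight} $w$ if each $X_{ij}$ has weight $w+\Delta_i-\Delta_j$.
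The \emph{order} of $X$ is $\max_{i,j}(\ord X_{ij}-\Delta_i+\Delta_j)$,
and the order of a row $\xi\in\mc P^\ell$ is $\max_j(\ord\xi_j+\Delta_j)$.
The Fr\'echet derivative $D$ of $P$ has weight $n$, order $n$ and leading coefficient $S$.

The module $\Omega$ of K\"ahler differentials of $\mc K$ is free over $\mc K[\partial]$ with basis $du_i$,
and we identify it with the space of rows $\mc K[\partial]^\ell$.
The derivation $\partial_t$ acts on $\Omega\subset\mc K(\partial)^\ell\subset\mc P^\ell$ by
\begin{equation}\label{eq:action}
\partial_t\cdot\xi=\xi_t+\xi D\,.
\end{equation}

By a \emph{recursion operator} we mean an invertible matrix $R$ over $\mc K(\partial)$,
of some weight $w\neq0$, such that $R_t=[D,R]$.
The last condition says that right multiplication by $R$ commutes with \eqref{eq:action}.
We do not require $R$ to be hereditary.
Replacing $R$ by $R^{-1}$, we assume that $w>0$.
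If the system is Hamiltonian for a local or rational Poisson structure $H$, then $H_t=DH+HD^*$.
Hence two such structures, non-degenerate and of different weights, give a recursion operator $H_1H_0^{-1}$.

A \emph{covering} is a field $\mc L\supset\mc K$ of finite transcendence degree,
with commuting extensions of $\partial$ and $\partial_t$.
A polynomial evolution system in $k\geq1$ fields is a \emph{quotient} of \eqref{eq:sys}
if it has a solution $v_1,\dots,v_k$ in some covering $\mc L$
with all the $v_j^{(m)}$ algebraically independent.
The module $\Omega_{\mc L}$ of differentials of $\mc L$ contains $\mc L[\partial]^\ell$ with finite codimension, so
\begin{equation}\label{eq:OmegaL}
\mc L(\partial)\otimes_{\mc L[\partial]}\Omega_{\mc L}=\mc L(\partial)^\ell\,.
\end{equation}
The $v_j^{(m)}$ are algebraically independent if and only if the $dv_j$ are linearly independent in \eqref{eq:OmegaL}.
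Thus $k\leq\ell$.
We call the system \emph{triangular} if it has a quotient with $k<\ell$.
If $k=\ell$, then $\mc L$ has finite transcendence degree over $\mb C(v_j^{(m)})$ too,
and we call the two systems \emph{equivalent}.
In that case the unknowns of each system are obtained from those of the other
by solving ordinary differential equations, as for the Miura transformation.

Let $\mc U$ be the algebraic closure of the union of the Picard-Vessiot extensions
of $(\mc K,\partial,\partial_t)$ \cite[App.D]{PS03}.
Its joint field of constants is $\mb C$, and each of its finite subsets lies in a covering.
Every finite dimensional $\mc K$-space with commuting lifts of $\partial$ and $\partial_t$
has a horizontal basis over $\mc U$.

\subsection{Drinfeld-Sokolov systems and the main theorem}\label{sec:2.2}

We recall the construction of \cite{DS85,Wil81,dGHM92} in its modified form.
Let $\mf g$ be a simple Lie algebra and $\sigma$ an automorphism with $\sigma^h=1$.
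Put $\omega=e^{2\pi i/h}$, let $\mf g_j$ be the $\omega^j$-eigenspace of $\sigma$, and let
$\hat{\mf g}=\bigoplus_{j\in\mb Z}\mf g_j\kappa^j$.
Suppose that $\ba\in\mf g_1$ is regular semisimple,
with centralizer $\mf t$ and root system $\Phi$, and let $\bb\in\mf t\cap\mf g_n$.
Put $\mf m=[\ba,\mf g]$ and $\mf m_j=\mf m\cap\mf g_j$.
Since no root vanishes on $\ba$, all orbits of $\sigma$ in $\Phi$ have $h$ elements. Hence
\begin{equation}\label{eq:dim}
\dim\mf m_0=|\Phi|/h\,.
\end{equation}
For a function $q$ with values in $\mf m_0$ there is a series $Y$ with values in $\prod_{j<0}\mf g_j\kappa^j$ such that
\begin{equation}\label{eq:dress}
\partial+\kappa\ba+q=e^{\ad Y}(\partial+\kappa\ba+U_-)\,,
\end{equation}
where $U_-$ has values in $\kappa^{-1}\mf t[[\kappa^{-1}]]$.
The series $e^{\ad Y}(\kappa^n\bb)$ does not depend on the choice of $Y$,
and its coefficients are differential polynomials in $q$.
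The \emph{Drinfeld-Sokolov system} is
\begin{equation}\label{eq:DS}
\big[\partial+\kappa\ba+q\,,\ \partial_t+\big(e^{\ad Y}(\kappa^n\bb)\big)_{\geq0}\big]=0\,.
\end{equation}
It is homogeneous with all $\Delta_i=1$, and the eigenvalues of its linear part are
\begin{equation}\label{eq:eigen}
(-1)^{n-1}\alpha(\bb)/\alpha(\ba)^n\,,\qquad \alpha\in\Phi/\sigma\,.
\end{equation}
We call $\sigma$ \emph{principal} if it is conjugate to $\omega^{\rho^\vee}\vartheta$,
where $\vartheta$ is a diagram automorphism with $\vartheta^h=1$,
and $\rho^\vee$ is half the sum of the positive coroots.

\begin{theorem}\label{thm:main}
A regular system with a recursion operator has a quotient which is
either a scalar linear equation $v_t=\lambda_iv^{(n)}$,
or a system \eqref{eq:DS}, with principal $\sigma$,
whose eigenvalues \eqref{eq:eigen} are distinct and lie among the $\lambda_i$.
In particular, if $\ell\geq2$ and the system is not triangular,
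it is equivalent to a Drinfeld-Sokolov system with the same eigenvalues.
\end{theorem}

The proof occupies the rest of this section and Sections \ref{sec:3}--\ref{sec:5}.

\subsection{Formal diagonalization}\label{sec:2.3}

Let $F=\lambda\partial^n+f\partial^{n-1}+\dots$ and $\tilde F=\tilde\lambda\partial^n+\tilde f\partial^{n-1}+\dots$
lie in $\mc P$, with $\lambda,\tilde\lambda\in\mb C^\times$.
Suppose that $X=\sum_{j\geq0}x_j\partial^{r-j}$, with $x_0\neq0$, satisfies
\begin{equation}\label{eq:inter}
X_t=\tilde FX-XF\,.
\end{equation}
Since $n\geq2$, comparing coefficients gives
\begin{equation}\label{eq:rec}
\tilde\lambda=\lambda\,,\qquad n\lambda x_j'+(\tilde f-f)x_j=Q_j\quad(j\geq0)\,.
\end{equation}
Here $Q_0=0$, and $Q_j$ is a differential polynomial in $x_0,\dots,x_{j-1}$,
their $t$-derivatives, and the coefficients of $F$ and $\tilde F$.
The next lemma is a weighted form of the diagonalization in \cite{MSY87}.

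\begin{lemma}\label{lem:diag}
There is an invertible matrix $T$ over $\mc V((\partial^{-1}))$, with $T^{\pm1}$ of weight and order $0$,
such that the rows $e_i$ of $T^{-1}$ satisfy
$$
\partial_t\cdot e_i=F_ie_i\,,\qquad F_i=\lambda_i\partial^n+\dots\in\mc V((\partial^{-1}))\,.
$$
If $R$ is a recursion operator, then $w\in\mb Z$ and $e_iR=r_iL_i^we_i$,
where $r_i\in\mb C^\times$ and $L_i=\partial+\dots$ has weight $1$.
The solutions of $X_t=[F_i,X]$ in $\mc P$ then form the field $\mb C((L_i^{-1}))$.
\end{lemma}
\begin{proof}
We have $S_{ij}=0$ unless $\Delta_i-\Delta_j\in\mb Z$,
so $S$ is diagonalized by a matrix $(t_{ij})$ with the same property.
Conjugation by $(t_{ij}\partial^{\Delta_i-\Delta_j})$ makes the leading term of $D$ diagonal.
Since the $\lambda_i$ are distinct, the off-diagonal terms of highest order $r<n$
are removed by a gauge transformation $1+X$, with $X$ of weight $0$ and order $r-n$.
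The possible orders form a discrete set, so the product $T$ of these transformations converges.

The $(i,j)$ entry of $T^{-1}RT$ satisfies \eqref{eq:inter} with $\tilde F=F_i$, $F=F_j$.
By \eqref{eq:rec}, this matrix is diagonal, and its diagonal entries, which are non-zero,
have constant leading coefficients.
They have weight $w$, hence order $w$, so they can be written as $r_iL_i^w$.
The derivation $\partial_t-\ad F_i$ kills $L_i^w$, hence, by leading terms, it kills $L_i$.
Any solution $X$ has a constant leading coefficient by \eqref{eq:rec},
and subtracting multiples of powers of $L_i$ proves the last claim.
\end{proof}

We shall also use the \emph{adjoint data}, in which $D$, $R$, $T$, $\Delta_i$
are replaced by $-D^*$, $R^*$, $(T^*)^{-1}$, $-\Delta_i$.
Then $e_i$ becomes the $i$-th row $e_i^*$ of $T^*$, $F_i$ becomes $-F_i^*$,
and $\lambda_i$ becomes $\lambda_i^*=(-1)^{n-1}\lambda_i$.

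\subsection{Lax modules}\label{sec:2.4}

Let $\kappa$ be a variable with $\partial\kappa=\partial_t\kappa=0$ and $E\kappa=\kappa$. Put
$$
z=\kappa^w\,,\qquad\mc O=\mc K[z^{\pm1}]\,,\qquad\mc F=\mc K((\kappa^{-1}))\,.
$$
A \emph{lattice} in an $\mc F$-space is the $\mc K[[\kappa^{-1}]]$-span of a basis.
A \emph{Lax module} is a finitely generated $\mc O$-module $M$ with operators $\nabla,\nabla_t,E$,
which lift $\partial,\partial_t,E$ by the Leibniz rule and satisfy \eqref{eq:comm}, such that
\begin{enumerate}[(L1)]
\item
$M$ is generated by a finitely generated $\mc K[z]$-submodule stable under $\nabla$ and $\nabla_t$;
\item
$M\otimes_{\mc O}\mc F=\bigoplus M_\theta$, where $\theta=(a,b)\in\mb C^2$,
and $M_\theta$ has a lattice stable under $\nabla-a\kappa$ and $\nabla_t-b\kappa^n$.
\end{enumerate}
The $\theta$ with $M_\theta\neq0$ are the \emph{types} of $M$.
Submodules are required to be stable under all three operators.
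Everything said about Lax modules applies also with $z$ replaced by $\kappa$.

\begin{lemma}\label{lem:lax}
\begin{enumerate}[(a)]
\item
Lax modules are free over $\mc O$.
Their subquotients, duals and tensor products are Lax modules.
The spaces $M_\theta$ are preserved by morphisms and by $E$, and types add under tensor products.
\item
If $a\neq0$, the action of $\mc K[\nabla]$ makes $M_\theta$ a finite dimensional $\mc P$-space.
\item
Let $Z\supset\mc K(z)$ be a subfield of $\End M\otimes\mc K(z)$ stable under the three operators.
Then $Z\cap\End M=\mc K[\zeta^{\pm1}]$, where $\zeta^m=z$ for some $m$,
and $\zeta$ commutes with $\nabla$ and $\nabla_t$.
If some $M_\theta$ is a line, then $z$ has an $m$-th root in $\mc F$.
\end{enumerate}
\end{lemma}
\begin{proof}
The ring $\mc O$ has no proper non-zero ideal stable under $\partial$ and $E$:
a monic generator of such an ideal would have constant coefficients and would be homogeneous.
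Applying this to the annihilator of the torsion of $M$, we see that $M$ is free.

Suppose that a non-zero space has types $(a,b)$ and $(\tilde a,\tilde b)$ at once.
The commuting operators $\nabla-a\kappa$ and $\nabla-\tilde a\kappa$ have bounded powers,
hence so does their difference. Thus $a=\tilde a$, and likewise $b=\tilde b$.
So spaces of different types have no common subquotient,
and a subspace stable under $\nabla,\nabla_t$ is the sum of its intersections with the $M_\theta$.
By \eqref{eq:comm} the off-diagonal blocks of $E$ commute with $\nabla$ and $\nabla_t$, so they vanish.
Part (a) follows.

In (b), $\nabla$ is $a\kappa$ times an operator congruent to $1$ on the lattice modulo $\kappa^{-1}$.
Hence series in $\nabla^{-1}$ converge, and a basis of the lattice is a basis over $\mc P$.

In (c), the discriminant of $Z\cap\End M$ generates a stable ideal, so it is a unit.
A connected unramified cover of the punctured line over $\mc K$ is given by $\zeta^m=z$.
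Derivations of $Z$ which kill $z$ kill $\zeta$.
Therefore $\zeta$ preserves each $M_\theta$, and on a line it acts by an element of $\mc F$.
\end{proof}

\subsection{The kernel of $A-zB$}\label{sec:2.5}

For a non-degenerate matrix differential operator $B$, let $\deg B$ be the degree of its Dieudonn\'e determinant.
It is additive on products and equals $\dim_{\mc K}\Omega/\Omega B$,
which is the dimension of the full kernel of $B$, cf.\ \cite[Sec.2.4]{DSKT14}.

The $\mc K[\partial]$-module $\{\xi\in\Omega\mid\xi R\in\Omega\}$ is free of rank $\ell$.
Write it as $\Omega B$, and put $A=BR$. It is stable under $\partial_t$ and $E$, so these operators act on
$$
\mc M(R)=\Omega[z^{\pm1}]\big/\,\Omega[z^{\pm1}](A-zB)\,.
$$
This is the module dual to the kernel of $A-zB$.

\begin{proposition}\label{prop:kernel}
$\mc M(R)$ is a Lax module. Its non-zero types are the $\ell w$ pairs
\begin{equation}\label{eq:types}
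(a,\lambda_ia^n)\,,\qquad 1\leq i\leq\ell\,,\quad r_ia^w=1\,,
\end{equation}
and for each of them $\mc M(R)_\theta$ is a line.
The projection to the sum of these lines is induced by the map
$\pi:\mc M(R)\to\mc K(\partial)^\ell\subset\mc P^\ell$, $z^j\xi\mapsto\xi R^j$.
The same holds for the adjoint data.
\end{proposition}
\begin{proof}
Since $\Omega A$ has finite codimension, $\Omega=\Omega_{\leq r}+\Omega A$ for some $r$,
where $\Omega_{\leq r}$ is the finite dimensional space of rows of order at most $r$.
A row $\xi$ of order greater than $r$ is $\xi_0+\eta R$, with $\xi_0\in\Omega_{\leq r}$ and $\eta\in\Omega B$.
By Lemma \ref{lem:diag}, $R^{-1}$ has order $-w$, so $\ord\eta\leq\ord\xi-w$.
In $\mc M(R)$ we have $\xi=\xi_0+z\eta$.
By induction, $\Omega_{\leq r}$ generates the image of $\Omega[z]$ over $\mc K[z]$. This proves (L1).
The rank of $\mc M(R)$ is
\begin{equation}\label{eq:count}
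\deg(A-zB)=\deg B+\sum_i\ord(r_iL_i^w-z)=\deg B+\ell w\,.
\end{equation}

Let $\epsilon=z^{-1}$, and let $W$ be a complement to $\Omega B$ in $\Omega$.
Solving order by order in $\epsilon$, we find
$\Omega[[\epsilon]]=W[[\epsilon]]\oplus\Omega[[\epsilon]](B-\epsilon A)$.
Hence $\mc M(R)\otimes\mc F$ has a quotient of type $0$ and dimension $\deg B$.
(It is dual to the space of Lenard-Magri sequences $B\psi_0=0$, $B\psi_{j+1}=A\psi_j$.)

Next, let $r_ia^w=1$, and let $\kappa$ act on $\mc Pe_i$ by $Xe_i\mapsto a^{-1}XL_ie_i$.
Then $\mc Pe_i$ is a line over $\mc F$, and $\pi$ makes it a quotient of $\mc M(R)\otimes\mc F$.
Expanding $\partial$ and $F_i$ in powers of $L_i$, we get
$$
\nabla e_i=(a\kappa+O(1))e_i\,,\qquad \nabla_te_i=\sum_{j\leq n}b_j\kappa^je_i\,,
$$
where $b_n=\lambda_ia^n$ and $b_j$ has weight $n-j$.
As $[\nabla,\nabla_t]=0$, the $b_j$ with $j>0$ are constant. So $b_j=0$ for $0<j<n$,
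and the line has type $(a,\lambda_ia^n)$.
The sum of these $\ell w$ lines is $\mc P^\ell\otimes_{\mc K((\epsilon))}\mc F$.

The types we have found are distinct, so $\mc M(R)\otimes\mc F$ maps onto the direct sum of all these quotients.
By \eqref{eq:count} the map is an isomorphism.
\end{proof}

\section{The Lie algebra of a Lax module}\label{sec:3}

\subsection{Characteristic elements}\label{sec:3.1}

Let $M$ be a Lax module. The operator $\nabla$ raises the differential order on $\Omega\otimes_{\mc K}M$ by exactly $1$.
Hence it is injective there, and
\begin{equation}\label{eq:parts}
\Omega\otimes M=\Big(\bigoplus_i du_i\otimes M\Big)\oplus\nabla(\Omega\otimes M)\,.
\end{equation}
In a basis write $\nabla=\partial+U$ and $\nabla_t=\partial_t+V$.
For a connection $\nabla_u=d+\Gamma:M\to\Omega\otimes M$, where $dz=0$,
we have $[\nabla_u,\nabla]=dU-\nabla\Gamma$.
By \eqref{eq:parts} for $\End M$, there is a unique $\nabla_u$ such that
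\begin{equation}\label{eq:chi}
[\nabla_u,\nabla]=dU-\nabla\Gamma=\sum_idu_i\otimes\chi_i\,,\qquad\chi_i\in\End M\,.
\end{equation}
The $\chi_i$ are the \emph{characteristic elements} \cite{Mar93}.
For $\xi\in\Omega$ put $\xi\cdot\chi=\sum_i\xi_i(\nabla)\chi_i$,
and let $\mf h(M)\subset\End M$ be the $\mc O$-span of these elements.

\begin{lemma}\label{lem:chi}
\begin{enumerate}[(a)]
\item
An $\mc O$-linear map between Lax modules which commutes with $\nabla$ commutes with $\nabla_u$ and the $\chi_i$.
\item
$[E,\nabla_u]=0$, $\ E\chi_i=(1-\Delta_i)\chi_i$, and $\nabla_t\chi=-D^*(\nabla)\chi$.
\item
$\mf h(M)$ is a submodule and a Lie subalgebra of $\End M$. It preserves all submodules of $M$,
and its image on a subquotient $N$ is $\mf h(N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $\nabla\phi=0$, then $\nabla(\nabla_u\phi)=-\sum du_i\otimes(\chi_i\phi-\phi\chi_i)$,
and both sides vanish by \eqref{eq:parts}. This gives (a).
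For (b), take the commutator of \eqref{eq:chi} with $E$ and with $\nabla_t$.
We find that
$$
\sum_i du_i\otimes\big(E\chi_i+(\Delta_i-1)\chi_i\big)=-\nabla[E,\nabla_u]\,,
$$
and that $\sum(D\,du)_i\otimes\chi_i+\sum du_i\otimes\nabla_t\chi_i$ lies in the image of $\nabla$.
Now integrate by parts and use \eqref{eq:parts}.
By (b), $\mf h(M)$ is a submodule. The claims on submodules and subquotients follow from (a).
The characteristic elements of $\End M$ are the $\ad\chi_i$.
So $\ad\mf h(M)$ preserves the submodule $\mf h(M)$.
\end{proof}

\begin{lemma}\label{lem:scalar}
Let $N$ be an irreducible Lax module over $\mc K[\kappa^{\pm1}]$ on which the $\chi_i$ are scalars.
Then $N$ has only one type.
\end{lemma}
\begin{proof}
Evaluate the form $\Gamma$ on the derivations $\partial$ and $\partial_t$, and put
$$
C=U-\Gamma(\partial)\,,\qquad \tilde C=V-\Gamma(\partial_t)\,.
$$
These endomorphisms do not depend on the basis, and they have weights $1$ and $n$ by Lemma \ref{lem:chi}(b).
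We have $\nabla U=U'$ and $\nabla V=U_t$, so $\nabla C$ and $\nabla\tilde C$ are scalars by \eqref{eq:chi}.
Hence the traceless parts $C_0,\tilde C_0$ commute with $\nabla$.
An endomorphism $X$ commuting with $\nabla$ commutes with $\nabla_u$,
so that $[C,X]=0$ and $\nabla_tX=[\tilde C,X]$.
It follows that $C_0$ and $\tilde C_0$ commute with $\nabla_t$.
The coefficients of their characteristic polynomials are killed by $\partial$ and are homogeneous,
so their eigenvalues lie in $\mb C\kappa$ and $\mb C\kappa^n$.
The eigenspaces are submodules. Hence $C$ and $\tilde C$ are scalars.

Now write \eqref{eq:chi} in a basis of $N\otimes\mc F$ made of bases of the lattices in (L2).
The entries of $\Gamma$ then lie in $\Omega((\kappa^{-1}))$, and $dU=O(1)$ is block diagonal.
In a block joining types with $a\neq\tilde a$ we have $\nabla\Gamma=0$, and the leading term shows that the block is zero.
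In a block with $a=\tilde a$, the operator $\nabla$ does not raise the degree in $\kappa$.
If positive powers of $\kappa$ occurred in this block of $\Gamma$,
the coefficient of the highest one in \eqref{eq:chi} would contradict the fact that $\nabla$ raises the differential order.
Thus $\Gamma=O(1)$.
The diagonal blocks of $C$ and $\tilde C$ are therefore $a\kappa+O(1)$ and $b\kappa^n+O(1)$,
and only one pair $(a,b)$ can occur.
\end{proof}

\subsection{Two cases}\label{sec:3.2}

Let $\mf h=\mf h(\mc M(R))$.
The radical of $\mf h\otimes\mc K(z)$, and the simple ideals of the quotient by it, are stable under derivations.
So the image of $\mf h$ in each of these simple ideals is a Lax module. We call it a \emph{simple quotient} of $\mf h$.

\begin{proposition}\label{prop:cases}
At least one of the following holds:
\begin{enumerate}[A)]
\item
there are a non-zero $\xi\in\mc K(\partial)^\ell$, an index $i$, and $p,s\in\mc K$ with $p_t=s'$, such that
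\begin{equation}\label{eq:caseA}
\partial_t\cdot\xi=\tilde F\xi\,,\qquad \tilde F=\lambda_i(\partial-p)^n+s\,;
\end{equation}
\item
$\mf h$ has a simple quotient with a non-zero type.
\end{enumerate}
\end{proposition}
\begin{proof}
Take a composition series of $\mc M(R)\otimes\mc K[\kappa^{\pm1}]$,
and let $N=M_1/M_0$ be the first factor with a non-zero type $\theta=(a,\lambda_ia^n)$.
Let $\mc A$ be the associative $\mc K(\kappa)$-algebra generated by $\mf h(N)$.
Its radical is stable under derivations, and its central idempotents are killed by them.
Since $N$ is irreducible, $\mc A$ is simple.
Since $N_\theta$ is a line, the center of $\mc A$ is $\mc K(\kappa)$, by Lemma \ref{lem:lax}(c).
Thus $\mf h(N)\otimes\mc K(\kappa)$ is reductive, and its center consists of scalars.

Suppose that B) fails. Then the semisimple part of $\mf h(N)$ has only type $0$.
So $\mc A\otimes\mc F$ preserves the line $N_\theta$.
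A central simple algebra with a one-dimensional module consists of scalars.
By Lemma \ref{lem:scalar}, $N$ has rank $1$.
By (L1) and (L2) it has a generator $y$ with
$$
\nabla y=(a\kappa+p)y\,,\qquad\nabla_ty=(\lambda_ia^n\kappa^n+s)y\,,\qquad p,s\in\mc K\,.
$$
Then $p_t=s'$ and $\nabla_ty=\tilde F(\nabla)y$.
Extend $\pi$ to a map $\mc M(R)\otimes\mc K[\kappa^{\pm1}]\to\bigoplus_{0\leq j<w}\kappa^j\mc K(\partial)^\ell$.
By Proposition \ref{prop:kernel} it kills $M_0$ but not $M_1$.
Any non-zero component $\xi$ of $\pi(y)$ satisfies \eqref{eq:caseA}.
\end{proof}

\section{Linear quotients corresponding to case A}\label{sec:4}

\begin{proposition}\label{prop:A}
In case A, the equation $v_t=\lambda_iv^{(n)}$ is a quotient of \eqref{eq:sys}.
\end{proposition}
\begin{proof}
Write $\xi=\sum_jX_je_j$. Then $X_j$ satisfies \eqref{eq:inter} with $F=F_j$, so $\xi=X_ie_i$.
Multiplying $\xi$ by an element of $\mc K^\times$ only changes $p$ and $s$,
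so we may assume that $X_i$ has leading coefficient $1$.
Equation \eqref{eq:rec} with $j=0$ gives $\tilde f=f$, hence $p\in\mc V$.
Then $s\in\mc V$, because $s'=p_t$.
By \eqref{eq:rec} and induction, all the coefficients of $X_i$ lie in $\mc V$.
Thus $\xi$ has coefficients in $\mc V$, and its value at $u=0$ is non-zero.

For $\eta\in\Omega$ put $\eta(u')=\sum_j\eta_j(\partial)u_j'$. This map commutes with $\partial$ and $\partial_t$.
Consider the left ideal
$$
I=\{X\in\mc K[\partial]\mid X\xi\in\Omega\,,\ (X\xi)(u')=0\}\,.
$$
It is non-zero, since we can clear the denominators of $\xi$,
and every element of $\mc K$ is killed by an operator of order $1$.
By \eqref{eq:caseA} it is stable under $X\mapsto X_t+X\tilde F$.
Write its monic generator as
$$
G=\sum_{j=0}^rg_j(\partial-p)^j\,,\qquad g_r=1\,.
$$
Not all the $g_j$ are constant.
Otherwise $G\xi\in\Omega$ would have coefficients in $\mc V$ and a non-zero value at $u=0$,
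and $(G\xi)(u')$ would have a non-zero linear part.

The space $\mc K[\partial]/I$ has dimension $r$ and carries commuting lifts of $\partial$ and $\partial_t$.
Hence the equations $G\psi=0$, $\psi_t=\tilde F\psi$ have solutions $\psi_1,\dots,\psi_r\in\mc U$ with non-zero Wronskian.
Choose $y\in\mc U^\times$ with $y'=py$ and $y_t=sy$.
The functions $v_k=\psi_k/y$ satisfy $v_t=\lambda_iv^{(n)}$ and $\sum_jg_jv^{(j)}=0$.
By Cramer's rule, the $g_j$ lie in the field generated by the $v_k^{(m)}$.
This field is stable under $\partial$ and contains a non-constant element of $\mc K$,
so it has infinite transcendence degree.
Therefore the derivatives of some $v_k$ are algebraically independent.
\end{proof}

\section{Drinfeld-Sokolov quotients corresponding to case B}\label{sec:5}

Let $\mf s$ be a simple quotient of $\mf h$ with a non-zero type.
We keep the notation $\chi_i$ for the images of the characteristic elements in $\mf s$.
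By Lemma \ref{lem:chi}(c), submodules of $\mf s$ are ideals.
Since Lax modules have no torsion, $\mf s$ is an irreducible Lax module.

\subsection{The types of $\mf s$}\label{sec:5.1}

Denote by $\chi^\theta$ the projection of the column $\chi$ to $\mf s_\theta$.

\begin{lemma}\label{lem:types}
\begin{enumerate}[(a)]
\item
Let $\theta=(a,b)$ be a non-zero type of $\mf s$. Then $a\neq0$, and $b=\lambda_i^*a^n$ for a unique $i$.
We have $e_j^*\cdot\chi^\theta\neq0$ if and only if $j=i$.
\item
$\mf s$ is a quotient of $\mc M(\mu R^*)$, compatibly with $\nabla$ and $\nabla_t$, for some $\mu\in\mb C^\times$.
\end{enumerate}
\end{lemma}
\begin{proof}
The set $\Omega\cdot\chi^\theta$ spans $\mf s_\theta$,
and by Lemma \ref{lem:chi}(b) it is stable under $\nabla$ and $\nabla_t$.
If $a=0$ it is bounded, so it generates a lattice of type $0$. Hence $a\neq0$.
By Lemma \ref{lem:lax}(b), the elements $v_j=e_j^*\cdot\chi^\theta$ are defined.
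They are not all zero, and $\nabla_tv_j=-F_j^*(\nabla)v_j$.
If $v_j\neq0$, the leading term of this equation gives $b=\lambda_j^*a^n$. This proves (a).

By Lemma \ref{lem:lax}(b) there is a relation $f(\kappa)v_i=0$,
where $f=\kappa^r+\sum_{j=1}^rX_j\kappa^{r-j}$ and $X_j\in\mc P$.
Take $r$ minimal, so that $X_r\neq0$.
The vector $v_i$ is an eigenvector of $E$.
Applying $E$ and $\nabla_t+F_i^*$ to the relation and using minimality,
we see that $X_j$ has weight $j$ and that $(X_j)_t=[-F_i^*,X_j]$.
By Lemma \ref{lem:diag}, $X_j\in\mb C(L_i^*)^j$.
So $f$ has a factor $\kappa-\nu L_i^*$, with $\nu\in\mb C^\times$.
Define $\mu$ by $\mu r_i=\nu^w$.

By (a), the projection of $\mf s$ to $\mf s_\theta$ lies in
$\mc P[\kappa^{\pm1}]v_i\simeq\mc P[\kappa]/\mc P[\kappa]f$.
Its composition with the reduction modulo $\kappa-\nu L_i^*$ is non-zero.
This composition kills the elements $(\mu\xi R^*-z\xi)\cdot\chi$, where $\xi,\xi R^*\in\Omega$,
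and their $\mc O$-span.
That span is thus a proper submodule of $\mf s$, so it is zero. This proves (b).
\end{proof}

Let $k$ be the number of indices $i$ that occur in Lemma \ref{lem:types}(a) as $\theta$ varies.
By Lemma \ref{lem:types}(b) and Proposition \ref{prop:kernel},
$\mf s$ has at most $kw$ non-zero types, and for each of them $\mf s_\theta$ is a line.

Apply Lemma \ref{lem:lax}(c) to the centroid of $\mf s\otimes\mc K(z)$.
It shows that $\mf s$ is a Lie algebra over $\mc K[\zeta^{\pm1}]$, with absolutely simple generic fibre,
where $\zeta=\kappa^h$ and $w=mh$.
The space $\mf s\otimes_{\mc O}\mc F$ is the sum of $m$ Galois conjugates of the simple Lie algebra
$$
\mf s_\infty=\mf s\otimes_{\mc K[\zeta^{\pm1}]}\mc F\,,
$$
and $\mf s_\infty$ is graded by types.
The subalgebra generated by the lines of non-zero type is an ideal, so it is all of $\mf s_\infty$.
The derived algebra of the component of type $0$ kills these lines, so it vanishes.
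The component of type $0$ is the centralizer of the semisimple elements $\ba,\bb$
that act on the component of type $(a,b)$ by $a$ and $b$.
Being abelian, it is a Cartan subalgebra, and the lines are its root spaces.

We may therefore identify $\mf s_\infty$ with $\mf g\otimes\mc F$, for a simple complex Lie algebra $\mf g$
with Cartan subalgebra $\mf t$ and root system $\Phi$,
in such a way that $\ba,\bb\in\mf t$ and the root $\alpha$ has type $(\alpha(\ba),\alpha(\bb))$.
By Lemma \ref{lem:types}(a), $\ba$ is regular. Counting types gives $m|\Phi|\leq kw$, that is,
\begin{equation}\label{eq:upper}
|\Phi|/h\leq k\,.
\end{equation}

\subsection{The loop algebra}\label{sec:5.2}

\begin{lemma}\label{lem:loop}
There is a principal automorphism $\sigma$ of $\mf g$, with $\sigma^h=1$, $\ba\in\mf g_1$ and $\bb\in\mf g_n$,
and an isomorphism
$$
\mf s\otimes\mc K((\zeta^{-1}))\simeq\hat{\mf g}\otimes_{\mb C[\zeta^{\pm1}]}\mc K((\zeta^{-1}))\,,
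$$
under which
\begin{equation}\label{eq:formal}
\nabla=\partial+\ad(\kappa\ba+U_-)\,,\qquad\nabla_t=\partial_t+\ad(\kappa^n\bb+V_-)\,,
\end{equation}
where $U_-,V_-\in\mf t\otimes\mc K[[\kappa^{-1}]]$.
\end{lemma}
\begin{proof}
The Galois automorphism $\gamma:\kappa\mapsto\omega\kappa$ acts on $\mf s_\infty$,
commutes with $\nabla$ and $\nabla_t$, and so fixes $\kappa\ba$ and $\kappa^n\bb$.
It acts on $\mf t$, the complex span of the coroots, as $\tau^{-1}$,
where $\tau\in\Aut\Phi$ satisfies $\tau^h=1$, $\tau\ba=\omega\ba$ and $\tau\bb=\omega^n\bb$.

We lift $\tau$ to $\mf g$ by a known argument, cf.\ \cite{RLYG12}.
Let $\vartheta$ be the diagram automorphism in the class of $\tau$, and put $\sigma=\omega^{\rho^\vee}\vartheta$.
The map $\omega^{-1}\sigma$ preserves the Kostant slice, which meets each regular orbit exactly once \cite{Kos63}.
It also preserves the orbit of $\ba$, so it fixes a conjugate of $\ba$.
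After conjugating $\sigma$, we have $\sigma\ba=\omega\ba$.
Then $\sigma\tau^{-1}$ acts on $\mf t$ as an element of the Weyl group fixing $\ba$, so $\sigma|_{\mf t}=\tau$.

The two semilinear actions $\gamma$ and $\sigma^{-1}\otimes\gamma$ on $\mf g\otimes\mc F$ agree on $\mf t$.
They differ by a $1$-cocycle with values in the adjoint torus.
Over the $C_1$ field $\mc K((\zeta^{-1}))$ every torus has trivial $H^1$ \cite{Ser97}.
So the two actions coincide after the identification is changed by an element of this torus.
Taking invariants gives the required isomorphism.
Finally, $\nabla-\partial$ and $\nabla_t-\partial_t$ are derivations preserving all root spaces,
and (L2) gives \eqref{eq:formal}.
\end{proof}

We need three standard facts. Let $\mb K\supset\mb C$ be an algebraically closed field.
For a $\mb C[\zeta^{\pm1}]$-algebra $\mc S$, let $G(\mc S)$ be the group of $\mc S$-linear automorphisms of $\hat{\mf g}\otimes\mc S$.
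We view its elements as $\Aut\mf g$-valued functions of $\kappa$.
\begin{enumerate}[(G1)]
\item
Let $\mc S$ be $\mb K[\zeta^{\pm1}]$, $\mb K((\zeta))$ or $\mb K((\zeta^{-1}))$.
A Lie algebra which is free of finite rank over $\mc S$, has unimodular Killing form, and is geometrically of type $\mf g$,
is the loop algebra of a diagram automorphism.
It is determined by the order of this automorphism \cite{Pia05,Ser97}.
\item
Every element of $G(\mb K((\zeta)))$ has the form $x(c)\,g\,g_+$.
Here $g\in G(\mb C[\zeta^{\pm1}])$, $g_+$ is regular at $\kappa=0$, and
$x(c)=\prod_{j=1}^r\exp(c_j\ad y_j)$, with $c\in\mb K^r$ and real root vectors $y_j\in\hat{\mf g}$.
The same holds at $\kappa=\infty$. This is the Bruhat decomposition \cite{Tit79}.
\item
In an algebraic family of elements of $G(\mb K((\zeta)))$, it is a Zariski open condition to have a factorization $g_-g_+$,
where $g_+$ is regular at $0$, and $g_-\in G(\mb K[\zeta^{\pm1}])$ is regular and equal to $1$ at $\infty$.
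Indeed, this means that the associated vector bundle on $\mb P^1$ is trivial.
The matrix factorization is then unique, so it respects the bracket and the Galois action.
\end{enumerate}

\begin{lemma}\label{lem:frame}
There is an isomorphism $\mf s\otimes_{\mc K}\mc U\simeq\hat{\mf g}\otimes_{\mb C}\mc U$ under which
$\nabla=\partial+\ad(\kappa\ba+q)$, where $q\in\mf m_0\otimes\mc U$ solves \eqref{eq:DS}.
\end{lemma}
\begin{proof}
We call an isomorphism with $\hat{\mf g}$ a frame, and we compare three frames.

Lemma \ref{lem:loop} gives a frame at $\infty$.
The constant terms $U_0,V_0$ of $U_-,V_-$ satisfy $(U_0)_t=V_0'$.
Over $\mc U$ they are removed by an element of the torus with Lie algebra $\mf t\cap\mf g_0$.
So we assume that $U_-,V_-=O(\kappa^{-1})$.

The discriminant of the Killing form of $\mf s$ generates a stable ideal, so it is a unit.
By (G1) and Lemma \ref{lem:loop} there is a global frame.

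By (L1), solving modulo successive powers of $z$,
we find that $\mf s\otimes\mc U((\zeta))$ has a basis killed by $\nabla$ and $\nabla_t$.
The vectors killed by both operators form a Lie algebra over $\mb C((\zeta))$,
which is $\hat{\mf g}\otimes\mb C((\zeta))$ by (G1).
This gives a frame at $0$ in which $\nabla=\partial$ and $\nabla_t=\partial_t$.

Let $g_0$ and $g_\infty$ express the two local frames in terms of the global one.
By (G2) at $\infty$, we can change the global frame so that $g_\infty=1+O(\kappa^{-1})$.
By (G2) at $0$, write $g_0^{-1}=x(c^0)\,g\,g_+$.
The element $g_0\,x(c)\,g$ has a factorization as in (G3) for $c=c^0$.
Since $\mb C^r$ is Zariski dense in $\mc U^r$, it has one for some $c\in\mb C^r$.
Change the frame at $0$ by the constant element $x(c)g$, and the global frame by $g_-$.
Now $g_0$ is regular at $0$, and $g_\infty=e^{\ad Y}$, with $Y$ of negative degree.

In the global frame write $\nabla=\partial+\ad U$ and $\nabla_t=\partial_t+\ad V$.
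Since $g_0$ is regular, $U$ and $V$ are polynomials in $\kappa$.
Conjugating \eqref{eq:formal} by $e^{\ad Y}$, we get
$$
U=\kappa\ba+q\,,\qquad V=\big(e^{\ad Y}(\kappa^n\bb)\big)_{\geq0}\,.
$$
Here $q=[Y_{-1},\ba]\in\mf m_0\otimes\mc U$, where $Y_{-1}$ is the coefficient of $\kappa^{-1}$ in $Y$,
and \eqref{eq:dress} holds.
So $[\nabla,\nabla_t]=0$ is the equation \eqref{eq:DS}.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}\label{sec:5.3}

Write $q=\sum_jq_jm_j$ in a basis $\{m_j\}$ of $\mf m_0$.
Choose a covering $\mc L\subset\mc U$ over which the frame of Lemma \ref{lem:frame} is defined.
In \eqref{eq:OmegaL} we have $dq_j=\sum_iJ_{ji}\,du_i$, for a matrix $J$ over $\mc L(\partial)$.
We must show that the rows of $J$ are independent.

A change of basis changes $dU$ by an element of the image of $\nabla$.
Apply this to \eqref{eq:chi} for the module $\mf s$, and project $\End\mf s$ orthogonally to $\ad\mf s$. We obtain
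\begin{equation}\label{eq:compare}
\sum_jdq_j\otimes m_j\equiv\sum_idu_i\otimes\chi_i\quad\text{ modulo }\ \nabla(\Omega_{\mc L}\otimes_{\mc K}\mf s)\,.
\end{equation}
Let $W$ be the sum of the components of non-zero type in $\mf s\otimes_{\mc O}\mc L((\kappa^{-1}))$.
It is a vector space over $\mc L((\partial^{-1}))$.
The map $\Omega_{\mc L}\otimes W\to W^\ell$ which sends $(\sum_iX_idu_i)\otimes v$ to $(X_i^*v)_i$
kills the image of $\nabla$.
So \eqref{eq:compare} gives $\chi_i=\sum_jJ_{ji}^*m_j$ in $W$.
Hence the span of the $\chi_i$ in $W$ has dimension at most $\rank J$.

By Lemma \ref{lem:types}(a), exactly $k$ of the vectors $e_i^*\cdot\chi\in W$ are non-zero,
and they involve disjoint sets of types. So this span has dimension $k$.
With \eqref{eq:dim} and \eqref{eq:upper} we get
$$
k\leq\rank J\leq\dim\mf m_0=|\Phi|/h\leq k\,.
$$
Thus the rows of $J$ are independent, and \eqref{eq:DS} is a quotient of \eqref{eq:sys} in $k$ fields.
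By Lemma \ref{lem:types}(a), the $k$ numbers \eqref{eq:eigen} are the $\lambda_i$ for the $k$ indices that occur.
Together with Propositions \ref{prop:cases} and \ref{prop:A}, this proves the theorem.
\qed

\section{Two field systems}\label{sec:6}

We first check that Drinfeld-Sokolov systems satisfy the hypotheses of Theorem \ref{thm:main}.
The passage from a Lax pair to a recursion operator is well known, see e.g.\ \cite{Sak95,GKS99}.

\begin{proposition}\label{prop:converse}
A regular Drinfeld-Sokolov system has a recursion operator of weight $h$ and is not triangular.
\end{proposition}
\begin{proof}
Take $u=q$, $z=\kappa^h$ and $M=\hat{\mf g}\otimes\mc K$, with $\nabla,\nabla_t$ given by \eqref{eq:DS}.
The characteristic elements are the $\ad m_i$.
Since $\ad\ba:\mf m_j\to\mf m_{j+1}$ is bijective,
the leading terms of the $\nabla^jm_i$ form a basis of $\bigoplus_{j\geq0}\mf m_j\kappa^j$.
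So the $m_i$ generate a free $\mc K[\partial]$-module $M'$ of rank $\ell$.
For each $r$, the image of $\bigoplus_{|j|\leq r}\mf g_j\kappa^j\otimes\mc K$ in $M/M'$
is finite dimensional and stable under $\nabla$.
Hence $\mc K(\partial)\otimes_{\mc K[\partial]}M=\mc K(\partial)^\ell$.
By Lemma \ref{lem:chi}(b), $\nabla_t$ acts here through $-D^*$.
Multiplication by $z$ is therefore the adjoint of a recursion operator of weight $h$.

The leading terms of $\mf h(M)$ form a Lie algebra containing all the $\ad\mf m_j\kappa^j$,
and $\mf m$ generates $\mf g$. So $\mf h(M)=\ad M$, and $M$ is irreducible by Lemma \ref{lem:chi}(c).
It follows that each of the maps $M\to\mc K(\partial)^\ell\to\mc Pe_j^*$ is injective.

Suppose that $v$ gives a quotient in fewer than $\ell$ fields, and let $dv=J\,du$.
The rows $\xi\in\mc L(\partial)^\ell$ with $\xi J^*=0$ form a proper non-zero subspace,
stable under $\xi\mapsto\xi_t-\xi D^*$.
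By \eqref{eq:rec}, the lines $\mc L((\partial^{-1}))e_j^*$ are pairwise non-isomorphic.
So this subspace has zero component along some $e_j^*$.
For $\xi\in\mc L[\partial]^\ell$, the vanishing of this component is a system of linear equations over $\mc K$
for the coefficients of $\xi$.
Hence it has a non-zero solution in $\mc K[\partial]^\ell=M'$, contrary to injectivity.
\end{proof}

\begin{corollary}\label{cor:two}
In a given number $\ell$ of fields, only finitely many pairs $(\mf g,\sigma)$ occur in Theorem \ref{thm:main}.
A regular non-triangular two field system with a recursion operator
is equivalent to a Drinfeld-Sokolov system from the following table:
$$
\begin{array}{c|c|c|c|c|c}
\hat{\mf g}&h&n&N&\text{least }n&\lambda_2/\lambda_1\text{ for the least }n\\ \hline
A_1^{(1)}&1&\text{even}&-&2&-1\\
A_2^{(1)}&3&\pm2\bmod 6&3&2&-1\\
C_2^{(1)}&4&\text{odd}&4&3&-1/2\\
G_2^{(1)}&6&\pm1\bmod 6&6&5&-1/9\\
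A_3^{(2)}&6&\pm1\bmod 6&6&5&-1/9\\
A_4^{(2)}&10&\pm1,\pm3\bmod 10&5&3&(3\sqrt5-7)/2\\
D_4^{(3)}&12&\pm1\bmod 6&12&5&26-15\sqrt3
\end{array}
$$
In the first row $\lambda_2/\lambda_1=-1$. In the others, for a suitable numbering of the eigenvalues,
\begin{equation}\label{eq:ratio}
\frac{\lambda_2}{\lambda_1}=\frac{1+\eta^n}{(1+\eta)^n}\,,
\end{equation}
where $\eta$ is a primitive $N$-th root of unity. All seven rows occur.
\end{corollary}
\begin{proof}
Let $e$ be the order of $\vartheta$, so that $e$ divides $h$, and let $h_{\mf g}$ be the Coxeter number.
Choose basic invariants of $\mf g$ which are eigenvectors of $\vartheta$.
One of them, of some degree $j\leq h_{\mf g}$, does not vanish at $\ba$, and then its eigenvalue is $\omega^{\pm j}$.
So $h\leq eh_{\mf g}$.
Since $h_{\mf g}\rank\mf g=|\Phi|=\ell h$, we get $\rank\mf g\leq e\ell$. This proves the first claim.

Let $\ell=2$, so that $h=|\Phi|/2$. For $e=1$ we get the first four rows.
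For $e>1$ the algebra is $A_2$, $A_3$, $A_4$ or $D_4$.
For $A_2$, $h=3$ is not divisible by $e=2$.
For $D_4$ with $e=2$ we have $h=12$, while the basic invariants have degrees $2,4,6,4$
and eigenvalues $1,1,1,-1$, none of which is $\omega^{\pm j}$.
The last three rows remain.

Let $\tau=\sigma|_{\mf t}$. For $h>1$, $\omega^n$ must be an eigenvalue of $\tau$.
Except for $A_3$, the rank equals the number of primitive $h$-th roots of unity, and these are all the eigenvalues.
For $A_3$ and $A_4$, $-\tau$ is a cycle of length $3$ and $5$ respectively,
so for $A_3$ there is also the eigenvalue $-1$.

Suppose that $\alpha+\tau^j\alpha$ is a root outside the orbit of $\alpha$.
Then \eqref{eq:eigen} gives \eqref{eq:ratio} with $\eta=\omega^{-j}$.
In rank $2$ take $\alpha$ short and $j=1$.
For $A_3$, with $\tau=-(123)$, take $\alpha=\varepsilon_1-\varepsilon_4$ and $j=1$.
For $A_4$, with $\tau=-(12345)$, take $\alpha=\varepsilon_1-\varepsilon_2$ and $j=6$.
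For $D_4$ we have $\tau^4-\tau^2+1=0$, so the orbits of $\tau^2$ are subsystems of type $A_2$,
$(\alpha,\tau^3\alpha)=0$, and $(\alpha,\tau^5\alpha)=-(\alpha,\tau\alpha)$.
The last number is non-zero, since $D_4$ does not contain $A_2\times A_2$.
So $\alpha+\tau^j\alpha$ is a root for $j=1$ or $5$, and it lies in the other orbit because $|1+\eta|\neq1$.

Discarding the ratios $0$ and $1$ gives the conditions on $n$.
The first row is the AKNS hierarchy, and the others are the modified KdV hierarchies of \cite{DS85}.
For the least $n$ they are regular, so they occur by Proposition \ref{prop:converse}.
\end{proof}

\section{Concluding remarks}\label{sec:7}

For triangular two field systems there are infinitely many families of eigenvalue ratios,
built from roots of unity of unbounded order \cite{BSW98,BSW01,Kam09}.
Corollary \ref{cor:two} shows that for non-triangular systems with a recursion operator
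only the orders $3,4,5,6$ and $12$ appear in \eqref{eq:ratio},
and that each such system is equivalent to a member of a hierarchy containing a flow of order $2$, $3$ or $5$.

Theorem \ref{thm:main} classifies systems up to equivalence.
It does not list the polynomial systems inside one class.
For example, the first row of the table accounts for both the non-linear Schr\"odinger system
and the Kaup-Broer system discussed in \cite[Sec.6]{DSKT14}.

Two restrictions remain. Systems with a repeated or a zero eigenvalue,
such as the vector non-linear Schr\"odinger system and the Ito system, are not covered.
Also, we have assumed a recursion operator.
We do not know whether a regular non-triangular system with infinitely many symmetries must have one.
By Theorem \ref{thm:main}, a positive answer would extend the classification to that definition of integrability.

\end{document}
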